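\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\alt}{alt}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Exponential growth of Hopf algebras and loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The loop space homology of a finite simply connected complex, over any
field, is shown to grow either polynomially or exponentially. The same
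method proves the Paternain--Petean conjecture on geodesic flows of zero
entropy.
\end{abstract}

\subjclass[2020]{Primary 55P35, 16T05; Secondary 16P90, 37B40, 53D25}
\keywords{Hopf algebra, primitive element, depth, loop space, topological
entropy}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A basic theorem of rational homotopy theory, due to F\'elix, Halperin and
Thomas, says that for a finite simply connected complex $X$ the sums
$\sum_{i\le n}\dim H_i(\Omega X;\mathbb Q)$ grow either polynomially or
exponentially \cite{FHT1}. Its proof uses Sullivan models, which are not
available modulo a prime. Over $\mathbb F_p$ the same authors proved that
these sums are either polynomially bounded or at least $K^{\sqrt n}$ for
some $K>1$, see \cite{FHT2,FHT4}. Their work left the following question,
which to our knowledge has remained open.

\begin{question}
\label{que0.1}
Let $X$ be a finite simply connected CW complex and let $p$ be a prime.
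Must $H_*(\Omega X;\mathbb F_p)$ have either polynomial or exponential
growth?
\end{question}

We answer it affirmatively. Throughout, $k$ is an arbitrary field and a
\emph{Hopf algebra} is a graded, connected, cocommutative Hopf algebra
$H=\bigoplus_{i\ge0}H_i$ over $k$. We write $H^+$ for its augmentation
ideal and $P=P(H)$ for its space of primitive elements. A nonnegatively
graded space $V$ has \emph{finite type} if each $V_i$ is finite
dimensional. It has \emph{polynomial growth} if $\dim V_{\le n}$ is bounded
by a polynomial in $n$, and \emph{exponential growth} if there is $K>1$
such that $\dim V_{\le n}\ge K^n$ for all large $n$. The graded dual of $V$
is denoted by $V^\vee$.

For $H$ of finite type, $\depth H$ is the least $m$ with
$\Ext^m_H(k,H)\ne0$. For general $H$ we put
\begin{equation}
\label{I0.1.1}\tag{I0.1.1}
\depth H=\inf\{m\mid \Tor^H_m(F^\vee,k)\neq0
\text{ for some free left module }F=F_{\ge0}\}.
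\end{equation}
The two definitions agree in finite type [Lemma \ref{lem2.3}(a)]. As in
\cite{FHT3}, $H$ is called \emph{elliptic} if it is finitely generated and
nilpotent. Elliptic Hopf algebras are noetherian and have polynomial growth.

\begin{theorem}[Dichotomy theorem]
\label{thm0.2}
Let $H$ be a Hopf algebra of finite depth. Then exactly one of the
following holds.
\begin{enumerate}
\item[(a)] $H$ is elliptic.
\item[(b)] $H$ has a finitely generated Hopf subalgebra $A$ such that
$P(A)$ has exponential growth.
\end{enumerate}
\end{theorem}

The closest earlier algebraic results known to us are the bound
$K^{\sqrt n}$ mentioned above and the exponential growth of infinite
dimensional graded Lie algebras of finite global dimension \cite{FHT6}.
Depth is the relevant invariant for topology, because it is bounded by the
Lusternik--Schnirelmann category \cite{FHLT}.

\begin{theorem}[Loop space theorem]
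\label{thm0.3}
Let $X$ be a simply connected CW complex of finite
Lusternik--Schnirelmann category, for instance one of finite dimension.
Then $H_*(\Omega X;k)$ is elliptic or has a finitely generated subalgebra
of exponential growth. In particular, the answer to Question \ref{que0.1}
is yes.
\end{theorem}

The space $X$ need not have finite type, and the growth is produced by
finitely many classes. These two features allow us to treat universal
covers of closed manifolds. By work of Gromov, Yomdin and Paternain, a
closed simply connected manifold with a $C^\infty$ geodesic flow of zero
topological entropy is rationally elliptic, see \cite{Gr,Pa}. Paternain and
Petean conjectured that, for an arbitrary fundamental group, zero entropy
forces the universal cover to have the rational homotopy type of a finite
elliptic complex. They proved this in dimensions four and five \cite{PP}.

\begin{theorem}[Entropy theorem]
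\label{thm0.4}
Let $M$ be a closed connected manifold with universal cover $\widetilde M$.
Suppose that some $C^\infty$ Reeb flow on the spherization $S^*M$, for
example a geodesic flow, has zero topological entropy. Then for every
field $k$,
\begin{enumerate}
\item[(a)] $H_*(\widetilde M;k)$ is finite dimensional, and
\item[(b)] $H_*(\Omega\widetilde M;k)$ has polynomial growth.
\end{enumerate}
In particular, the Paternain--Petean conjecture holds in all dimensions.
\end{theorem}

Frauenfelder and Schlenk \cite{FS} used Hopf algebras to study manifolds
that are not of finite type. For virtually polycyclic $\pi_1(M)$, and under
an assumption on loop space homology, they showed that the number of
geodesics of length at most $T$ between non-conjugate points grows at least
like $e^{\sqrt T}$. Our proof gives a bound $e^{cT}$, for any $\pi_1(M)$,
whenever (a) or (b) fails over some field.

All three theorems come from the following inequality.

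\begin{theorem}[Lower bound theorem]
\label{thm0.5}
Let $H$ be a Hopf algebra of finite type and finite depth. There are an
integer $\nu\ge1$ and a real number $\eta>0$ such that
\begin{equation}
\label{I0.5.1}\tag{I0.5.1}
\sum_{i=2l}^{2l+2\nu}\dim P_i\ \ge\ \eta\,(\dim P_l)^2
\end{equation}
whenever $l>\nu$ and $\dim P_l>\depth H$.
\end{theorem}

The method starts from an idea of Wang, Zhang and Zhuang
\cite[Lemma 1.1 and Theorem 1.5]{WZZ}. They bound the growth of a Hopf
algebra from below by applying the coproduct to a relation among products
of skew primitive elements. The leading term of the result has a skew
primitive factor split off as a tensor factor. We use this first for
relations [Lemma \ref{lem1.1}], and then for the cocycle equation of a
nonzero class in $\Ext^m_H(k,H)$. Each use turns a space of primitive
elements into a space of matrix coefficients, and the errors factor through
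Lie brackets. After $m+1$ steps an identity matrix has been written as a
sum of errors. Comparing ranks shows that many brackets are linearly
independent.

Two other ingredients have earlier sources. That commuting ideals raise the
depth is a theme of \cite{FHJLT,FHLT}, and Theorem \ref{thm1.5} can be read
as an approximate form of this principle. Deducing exponential growth by
iterating a quadratic inequality is the strategy of \cite{FHT1}.

We do not prove that $H$ contains a free subalgebra in case (b) of Theorem
\ref{thm0.2}. Nor do we prove that $H_*(\widetilde M;\mathbb Z)$ is
finitely generated in Theorem \ref{thm0.4}, since fields do not detect the
infinite generation of a group such as $\mathbb Z[1/2]$.

We refer to \cite{MM} for graded Hopf algebras and to \cite{FHT5} for
differential graded modules and rational homotopy theory.

\section{Lower Bound Theorem}
\label{sec1}

This section contains the proof of Theorem \ref{thm0.5}. All modules are
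graded, and $\Hom$ denotes the span of the homogeneous $k$-linear maps. We
work in the symmetric monoidal category of graded vector spaces, and do not
display the Koszul signs caused by interchanging graded symbols.

The adjoint action $h\cdot x=\sum h_1xS(h_2)$ preserves $P$, because $H$ is
cocommutative. For $y,y'\in P$ we have $y\cdot y'=[y,y']$. For every
$H$-module $G$, the action map $P\otimes G\to G$ is $H$-linear. If
$V\subset P$ is a graded subspace and $c\ge0$, put
$$V^{[c]}=H_{\le c}\cdot V\subset P .$$

\begin{lemma}
\label{lem1.1}
Let $W\subset P$ be a graded subspace concentrated in degrees $\ge l$. Then
the multiplication map $W\otimes H\to H$ is injective in degrees $<2l$.
\end{lemma}

\begin{proof}
Let $\sum_\alpha y_\alpha h_\alpha=0$ be a nontrivial homogeneous relation
of degree $<2l$, where the $y_\alpha\in W$ are homogeneous and linearly
independent, and the $h_\alpha$ are homogeneous and nonzero. Let $e$ be the
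largest degree of an $h_\alpha$. Then $e<l$. Applying $\Delta$ gives
$$\sum_\alpha(y_\alpha\otimes1)\Delta(h_\alpha)
+\sum_\alpha(1\otimes y_\alpha)\Delta(h_\alpha)=0 .$$
The second sum lies in $H\otimes H_{\ge l}$. So the component in
$H\otimes H_e$ is $\sum_{\deg h_\alpha=e}y_\alpha\otimes h_\alpha$. This is
nonzero, a contradiction.
\end{proof}

\begin{definition}
\label{def1.2}
Let $\nu\ge1$. A sequence $V_0,\dots,V_m$ of nonzero finite dimensional
graded subspaces of $P_{>\nu}$ is \emph{$\nu$-separated} if, for every $i$,
\begin{equation}
\label{I1.2.1}\tag{I1.2.1}
V_i\cap\Big(V_iH^++\sum_{j<i}V_j^{[\nu]}H+\sum_{j>i}HV_jH\Big)=0 .
\end{equation}
\end{definition}

\begin{lemma}
\label{lem1.3}
Condition \eqref{I1.2.1} holds for all $i$ in each of the following cases.
\begin{enumerate}
\item[(a)] The $V_i$ lie in a single $P_l$ and their sum is direct.
\item[(b)] The $V_i$ lie in degrees belonging to an interval $[l,2l)$, and
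for $j<i$ all degrees of $V_j^{[\nu]}$ are smaller than all degrees of
$V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The degree $l$ part of the sum in \eqref{I1.2.1} is
$\sum_{j\ne i}V_j$.

(b) For $j>i$, the ideal $HV_jH$ vanishes in the degrees of $V_i$. Put
$W'=\sum_{j<i}V_j^{[\nu]}$, so that $V_i\cap W'=0$. Inside
$(V_i\oplus W')\otimes H$, the subspace $V_i\otimes1$ meets
$V_i\otimes H^++W'\otimes H$ trivially. Now apply Lemma \ref{lem1.1} to
$V_i\oplus W'$.
\end{proof}

For an $H$-module $W$, let $C^r(W)=\Hom(H^{\otimes r},W)$ be the bar
cochain complex. It computes $\Ext_H(k,W)$, and its differential is
\begin{equation}
\label{I1.3.1}\tag{I1.3.1}
\begin{aligned}
(d\phi)(a_0,\dots,a_r)={}&a_0\phi(a_1,\dots,a_r)
+\sum_{i=1}^{r}(-1)^i\phi(a_0,\dots,a_{i-1}a_i,\dots,a_r)\\
&+(-1)^{r+1}\phi(a_0,\dots,a_{r-1})\epsilon(a_r).
\end{aligned}
\end{equation}
We set $C^r(W)=0$ for $r<0$.

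We need cochains with additional primitive arguments and with matrix
coefficients. For a finite set $T$ of integers, let $P^T$ be the tensor
product of copies of $P$ indexed by $T$, in increasing order. We write its
pure tensors as $y_T=\bigotimes_{i\in T}y_i$. Let $G$ be an $H$-module, let
$Z$ be a finite dimensional graded space with trivial $H$-action, and let
$I$ be a finite set of integers. Define
$$\K^n(I;Z,G)=\bigoplus_{T\subset I}
C^{n-|T|}\big(\Hom(P^T\otimes Z,\,Z\otimes G)\big).$$
For $\phi=(\phi_T)_{T\subset I}$ and $\zeta\in Z$ put
\begin{equation}
\label{I1.3.2}\tag{I1.3.2}
(\delta\phi)_T(a)(y_T\otimes\zeta)=\sum_{i\in T}(-1)^{|\{j\in T\mid j<i\}|}
\;y_i\,\phi_{T\setminus\{i\}}(a)(y_{T\setminus\{i\}}\otimes\zeta).
\end{equation}
The operator $\delta$ is induced by $H$-linear maps of coefficient modules,
so it commutes with $d$. Let $D$ be the operator which equals
$d+(-1)^r\delta$ on each summand $C^r$.

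We say that $\phi$ is \emph{of bracket type} if every value $\phi_T(a)$ is
a sum, over the pairs $i<j$ in $T$, of linear maps that factor through
$$P^T\otimes Z\to P\otimes P^{T\setminus\{i,j\}}\otimes Z,\qquad
y_T\otimes\zeta\mapsto[y_i,y_j]\otimes y_{T\setminus\{i,j\}}\otimes\zeta .$$

\begin{lemma}
\label{lem1.4}
Let $I$, $Z$ and $G$ be as above.
\begin{enumerate}
\item[(a)] $D^2\phi$ is of bracket type for every $\phi$.
\item[(b)] For each homogeneous cocycle $u\in C^m(G)$ there is a
homogeneous $\phi\in\K^m(I;k,G)$ such that $\phi_\emptyset$ is cohomologous
to $u$ and $D\phi$ is of bracket type.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $D^2=\delta^2$. In $(\delta^2\phi)_T$, the two terms belonging
to a pair $i<j$ add up to $\pm[y_i,y_j]\phi_{T\setminus\{i,j\}}$.

(b) We use the Hochschild--Serre double complex of a semidirect product.
Let $\widehat H=H\#H$ be the smash product for the adjoint action. The map
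$\mu:\widehat H\to H$, $x\#h\mapsto xh$, is a homomorphism of augmented
algebras which is the identity on $1\#H$. View $G$ as an
$\widehat H$-module through $\mu$. Then the restriction map
$\Ext_{\widehat H}(k,G)\to\Ext_{1\#H}(k,G)$ is surjective.

Let $B$ and $B'$ be two copies of the bar resolution of $k$ over $H$. Let
$x\#h$ act on $B$ as $\epsilon(x)h$. Let it act on
$B'_s=H\otimes H^{\otimes s}$ by the diagonal adjoint action of $h$,
followed by left multiplication by $x$. The module $B'_s$ is induced from
$1\#H$, and $B_r$ is free over $1\#H$. Hence $B\otimes B'$ is a free
resolution of $k$ over $\widehat H$. Applying $\Hom_{\widehat H}(-,G)$
gives the double complex $C^r(C^s(G))$, in which $H$ acts on the inner
arguments by the adjoint action. Its total differential is $d+(-1)^rd'$,
where $d'$ is the inner bar differential. Projection to $s=0$ induces the
restriction map above. So there is a homogeneous total cocycle
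$(u_s)_{s\ge0}$, with $u_s\in C^{m-s}(C^s(G))$, such that $u_0$ is
cohomologous to $u$.

Let $\alt:P^{\otimes s}\to H^{\otimes s}$ be the $H$-linear map
$\sum_\sigma\operatorname{sgn}(\sigma)\sigma$, and put
$\phi_T(a)=u_{|T|}(a)\circ\alt$. For $\psi\in C^s(G)$, expanding
\eqref{I1.3.1} gives the usual formula \cite[XIII.7]{CE}
$$\begin{aligned}
(d'\psi)(\alt(y_0,\dots,y_s))={}&\sum_i(-1)^iy_i\,
\psi(\alt(\dots,\widehat{y_i},\dots))\\
&+\sum_{i<j}(-1)^{i+j}
\psi(\alt([y_i,y_j],\dots,\widehat{y_i},\dots,\widehat{y_j},\dots)).
\end{aligned}$$
The first sum is the one in \eqref{I1.3.2}. So the cocycle equation for
$(u_s)$ says that $D\phi$ is of bracket type.
\end{proof}

The next theorem is the central step of the paper. For $m=0$ it asserts
that no $\nu$-separated sequence exists.

\begin{theorem}
\label{thm1.5}
Let $H$ have finite type and let $\Ext^m_H(k,H)\neq0$. For all sufficiently
large $\nu$ the following holds. If $V_0,\dots,V_m$ is $\nu$-separated,
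then there are $i<j$ such that
$$\dim\,[V_i^{[\nu]},V_j^{[\nu]}]\ \ge\ \frac1\nu\,\dim V_i\,\dim V_j .$$
\end{theorem}

\begin{proof}
Suppose not. Then for infinitely many $\nu$ there is a $\nu$-separated
sequence $V_0,\dots,V_m$, depending on $\nu$, such that
\begin{equation}
\label{I1.5.1}\tag{I1.5.1}
\dim\,[V_i^{[\nu]},V_j^{[\nu]}]<N_iN_j/\nu\quad\text{for all }i<j,
\qquad\text{where }N_i=\dim V_i .
\end{equation}
All limits below are taken along these values of $\nu$.

\smallskip
\emph{Step 1: a functional that does not depend on $\nu$.}
Fix a homogeneous cocycle $u\in C^m(H)$ which is not a coboundary. Since
$H$ has finite type, $C^*(H)$ is the graded dual of the bar complex
$H^\vee\otimes H^{\otimes *}$. So some homogeneous cycle of the latter
pairs with $u$ to give $1$. This cycle is a functional
$$\lambda(\phi)=\sum_{t=1}^{t_0}f_t(\phi(a_t)),\qquad
f_t\in H^\vee,\quad a_t\in H^{\otimes m},$$
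which vanishes on coboundaries and has $\lambda(u)=1$. Choose $e$ such that
all $f_t$ vanish on $H_{>e}$, and put $G_{-1}=H/H_{>e}$. Then $\lambda$ is
defined on $C^m(G_{-1})$. It vanishes on coboundaries there too, because
cochains lift from $G_{-1}$ to $H$.

For a finite dimensional trivial module $Z$, replacing $f_t$ by
$\id_Z\otimes f_t$ gives a map
$$\lambda:C^m(\Hom(Z,Z\otimes G_{-1}))=\End(Z)\otimes C^m(G_{-1})
\longrightarrow\End(Z).$$
It kills coboundaries, and for homogeneous $\phi$ it satisfies
\begin{equation}
\label{I1.5.2}\tag{I1.5.2}
\rank\lambda(\phi)\le\sum_{t=1}^{t_0}\rank\phi(a_t).
\end{equation}
From now on $\nu\ge e$, and all cochains are homogeneous.

\smallskip
\emph{Step 2: the coefficient modules.}
For $0\le s\le m$ put
$$M_s=H\Big/\sum_{j>s}HV_jH,\qquad G_s=M_s\otimes G_{s-1}.$$
The counits of the $M_i$ give $H$-linear surjections $G_s\to G_{s-1}$. Let
$\epsilon_s:G_s\to G_{-1}$ be their composite, with $\epsilon_{-1}=\id$.
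The space $V_s$ annihilates $G_{-1}$, and it annihilates $M_i$ for $i<s$.
Since its elements are primitive, it annihilates $G_{s-1}$.

By \eqref{I1.2.1} there is a degree-preserving linear map
$\pi_s:M_s\to V_s$ which is the identity on $V_s$ and kills the images of
$V_sH^+$ and of $V_i^{[\nu]}H$ for $i<s$. Let $x\in M_s$ and
$g\in G_{s-1}$. From $\Delta(y)=y\otimes1+1\otimes y$ we obtain
\begin{equation}
\label{I1.5.3}\tag{I1.5.3}
(\pi_s\otimes\id)\big(y(x\otimes g)\big)=
\begin{cases}
\epsilon(x)\,y\otimes g&\text{if }y\in V_s,\\
\pi_s(x)\otimes yg&\text{if }y\in V_i^{[\nu]}\text{ and }i<s.
\end{cases}
\end{equation}

\smallskip
\emph{Step 3: negligible cochains.}
Let $I\subset\{0,\dots,m\}$, and let $\phi\in\K^n(I;Z,G)$, where $\phi$,
$Z$ and $G$ depend on $\nu$. Put
$V_T^{[c]}=\bigotimes_{i\in T}V_i^{[c]}$ and $N_T=\prod_{i\in T}N_i$. We
call $\phi$ \emph{negligible}, and write $\phi\approx0$, if
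$$\rank\Big(\phi_T(a)\big|_{V_T^{[c]}\otimes Z}\Big)=o(N_T\dim Z)
\qquad(\nu\to\infty)$$
for every $T$, every fixed $c$, and every fixed homogeneous
$a\in H^{\otimes(n-|T|)}$. The same notation is used for single components.
Sums of two negligible cochains are negligible. Three further rules hold.
\begin{enumerate}
\item[(N1)] If $\phi_T\approx0$, then $d\phi_T\approx0$.
\item[(N2)] If $\phi\approx0$, then $\delta\phi\approx0$.
\item[(N3)] Cochains of bracket type are negligible.
\end{enumerate}
For (N1), formula \eqref{I1.3.1} writes $(d\phi_T)(a)$ as a finite sum of
maps $h\circ\phi_T(a')\circ h'$. Here $a'$ and the homogeneous elements
$h,h'\in H$ do not depend on $\nu$, and $h'$ maps $V_T^{[c]}$ into
$V_T^{[c+\deg h']}$. For (N2), the $i$th term of \eqref{I1.3.2} factors
through $\id\otimes\phi_{T\setminus\{i\}}(a)$, and
$$\dim V_i^{[c]}\le(\dim H_{\le c})N_i=O(N_i).$$
For (N3), the term of the pair $i<j$, restricted to $V_T^{[c]}\otimes Z$,
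factors through
$$[V_i^{[c]},V_j^{[c]}]\otimes V^{[c]}_{T\setminus\{i,j\}}\otimes Z.$$
By \eqref{I1.5.1}, this space has dimension $O(\nu^{-1}N_T\dim Z)$.

\smallskip
\emph{Step 4: removing the primitive arguments.}
For $-1\le s\le m$ put $I_s=\{0,\dots,s\}$ and
$Z_s=V_{s+1}\otimes\dots\otimes V_m$, with the trivial $H$-action. Thus
$I_{-1}=\emptyset$ and $Z_m=k$. We prove the following claim by descending
induction on $s$.

\smallskip
\noindent\emph{Claim.} There is $\phi\in\K^m(I_s;Z_s,G_s)$ such that
\begin{equation}
\label{I1.5.4}\tag{I1.5.4}
D\phi\approx0,\qquad \phi_{I_s}\approx0,\qquad
\lambda(\epsilon_s\phi_\emptyset)=\id_{Z_s}.
\end{equation}

Let $s=m$. As $H$ is a free module, the projection $H\to G_{-1}$ lifts to a
module map $H\to G_m$. Apply Lemma \ref{lem1.4}(b) to the image of $u$ in
$C^m(G_m)$. The first condition follows from (N3). The second holds because
$|I_m|>m$, so that $\phi_{I_m}=0$. The third follows from $\lambda(u)=1$.

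Now suppose that $\phi$ satisfies \eqref{I1.5.4} for some $s\ge0$. Write
$I=I_s$ and $J=I_{s-1}$. We have $(D\phi)_I=d\phi_I\pm(\delta\phi)_I$.
Therefore (N1) gives
\begin{equation}
\label{I1.5.5}\tag{I1.5.5}
(\delta\phi)_I\approx0 .
\end{equation}
Let $\bar\phi$ be obtained from $\phi$ by keeping the components with
$T\subset J$ and applying the map $G_s\to G_{s-1}$. Both operations commute
with $D$. Since $Z_{s-1}=V_s\otimes Z_s$, we may put
$$\chi=\id_{V_s}\otimes\,\bar\phi\ \in\ \K^m(J;Z_{s-1},G_{s-1}).$$
Tensoring with $\id_{V_s}$ multiplies all ranks by $N_s$, and
$\dim Z_{s-1}=N_s\dim Z_s$. Hence
$$D\chi\approx0,\qquad
\lambda(\epsilon_{s-1}\chi_\emptyset)=\id_{Z_{s-1}} .$$
It remains to correct the component $\chi_J$.

For $T\subset J$ define a linear map
$$\Pi:\Hom(P^{T\cup\{s\}}\otimes Z_s,\,Z_s\otimes M_s\otimes G_{s-1})
\longrightarrow\Hom(P^T\otimes Z_{s-1},\,Z_{s-1}\otimes G_{s-1})$$
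by restricting the argument $y_s$ to $V_s$, applying $\pi_s$ to the factor
$M_s$, and moving the resulting factor $V_s$ to the front. We apply $\Pi$
to the values of cochains. It need not commute with $d$, and we do not
require this. It does not increase ranks, and
$N_{T\cup\{s\}}\dim Z_s=N_T\dim Z_{s-1}$. So it preserves negligibility.

Define $\psi\in\K^{m-1}(J;Z_{s-1},G_{s-1})$ by
$$\psi_{J\setminus\{i\}}=\Pi\phi_{I\setminus\{i\}}\qquad(i\in J),$$
all other components being zero. Apply $\Pi$ to the expression
\eqref{I1.3.2} for $(\delta\phi)_I$. By the first line of \eqref{I1.5.3},
the term $i=s$ becomes $(-1)^s\chi_J$. Since $s$ is the last element of
$I$, each $i<s$ carries the same sign in $I$ as in $J$. So by the second
line of \eqref{I1.5.3}, the other terms become $(\delta\psi)_J$, provided
that $y_i\in V_i^{[\nu]}$ for $i\in J$. Thus
$$\Pi\big((\delta\phi)_I\big)=(-1)^s\chi_J+(\delta\psi)_J
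\qquad\text{on }V_J^{[\nu]}\otimes Z_{s-1}.$$
Any fixed $c$ is eventually at most $\nu$. So \eqref{I1.5.5} gives
$(-1)^s\chi_J+(\delta\psi)_J\approx0$.

Since $\psi_J=0$, we have $(D\psi)_J=\pm(\delta\psi)_J$. For the
appropriate sign, the cochain $\phi'=\chi\pm D\psi$ therefore satisfies
$\phi'_J\approx0$. Next, $D\phi'=D\chi\pm D^2\psi\approx0$ by Lemma
\ref{lem1.4}(a) and (N3). Finally,
$\phi'_\emptyset=\chi_\emptyset\pm d\psi_\emptyset$, and $\lambda$ kills
coboundaries. So $\phi'$ satisfies \eqref{I1.5.4} for $s-1$, and the claim
is proved.

\smallskip
\emph{Step 5: the contradiction.}
For $s=-1$ the claim gives $\phi_\emptyset\approx0$ and
$\lambda(\phi_\emptyset)=\id_{Z_{-1}}$. The $a_t$ do not depend on $\nu$,
so \eqref{I1.5.2} yields $\dim Z_{-1}=o(\dim Z_{-1})$. This is impossible,
since $Z_{-1}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.5}]
Let $m=\depth H$ and take any $\nu$ as in Theorem \ref{thm1.5}. If $l>\nu$
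and $\dim P_l>m$, write $P_l=V_0\oplus\dots\oplus V_m$ with
$\dim V_i\ge\dim P_l/(2m+2)$. This sequence is $\nu$-separated by Lemma
\ref{lem1.3}(a). Each $[V_i^{[\nu]},V_j^{[\nu]}]$ consists of primitive
elements with degrees in $[2l,2l+2\nu]$. Hence \eqref{I0.5.1} holds with
$\eta=\nu^{-1}(2m+2)^{-2}$.
\end{proof}

\section{Dichotomy Theorem}
\label{sec2}

We prove Theorem \ref{thm0.2} first for finitely generated Hopf algebras,
and then pass to the general case.

\begin{proposition}
\label{prop2.1}
Let $H$ be a finitely generated Hopf algebra of finite depth. Then $P$ has
exponential growth or $H$ has polynomial growth.
\end{proposition}

\begin{proof}
Let $m=\depth H$. Choose $\nu$ as in Theorem \ref{thm1.5}, so large that
$H$ is generated in degrees $\le\nu$. Put $d_l=\dim P_l$. By Theorem
\ref{thm0.5} there is a constant $C>m$ with the following property. If
$l>\nu$ and $d_l>m$, then $d_{l'}\ge d_l^2/C$ for some
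$l'\in[2l,2l+2\nu]$.

Suppose that $d_{l_0}\ge2C$ for some $l_0>\nu$. Iterating, we find degrees
$l_i$ such that
$$l_i+2\nu\le2^i(l_0+2\nu),\qquad d_{l_i}\ge C\,2^{2^i}.$$
Given $n\ge l_0+2\nu$, take the largest $i$ with $2^i(l_0+2\nu)\le n$. Then
$\dim P_{\le n}\ge C\,2^{n/(2l_0+4\nu)}$, so $P$ has exponential growth.

From now on assume that $d_l<2C$ for all $l>\nu$. List the set
$\{l>\nu\mid P_l\neq0\}$ in increasing order, and cut the list wherever two
consecutive terms differ by more than $\nu$. Call the pieces \emph{runs}.

\smallskip
\noindent\emph{Claim A. The runs have bounded cardinality.}

Let $w\ge1$ and $b=(m+1)(w+\nu)$. Suppose that a run contains consecutive
terms $n_1<\dots<n_b$ with $n_1\ge b\nu$. Then
$n_b\le n_1+(b-1)\nu<2n_1$. For $0\le i\le m$, let $V_i$ be the sum of the
$P_{n_t}$ with $i(w+\nu)<t\le i(w+\nu)+w$. Then $\dim V_i\ge w$, and the
degrees of $V_{i+1}$ exceed those of $V_i$ by more than $\nu$. So the
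sequence is $\nu$-separated by Lemma \ref{lem1.3}(b). The spaces
$[V_i^{[\nu]},V_j^{[\nu]}]$ have degrees in $[2n_1,2n_1+2b\nu]$. Theorem
\ref{thm1.5} therefore gives
$$w^2/\nu\le2C(2b\nu+1).$$
The right side is linear in $w$, so we can fix $w$ for which this
inequality fails. Then every run has fewer than $b+b\nu$ terms.

\smallskip
\noindent\emph{Claim B. $\dim P_{\le n}=O(\log n)$.}

For a run $R$ put $P_R=\bigoplus_{l\in R}P_l$. Since $H$ is generated in
degrees $\le\nu$, the space $P_R$ is stable under the adjoint action. Hence
$P_R^{[\nu]}=P_R$, and $[P_R,P_{R'}]\subset P_R\cap P_{R'}=0$ for
$R\neq R'$. By Lemma \ref{lem1.3}(b) and Theorem \ref{thm1.5}, an interval
$[l,2l)$ cannot contain $m+1$ runs. So it meets at most $m+2$ runs. By
Claim A and the bound $d_i<2C$, the sums $\sum_{l\le i<2l}d_i$ are bounded.
This proves Claim B.

\smallskip
Suppose that $k$ has characteristic zero. Then $H=U(P)$ by \cite{MM}, and
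$P$ is generated as a Lie algebra by $P_{\le\nu}$. By Claim B there is
$l\ge\nu$ with $P_{l+1}=\dots=P_{l+\nu}=0$. It follows that $P=P_{\le l}$.
So $P$ is finite dimensional and $H$ has polynomial growth.

Suppose that $k$ has characteristic $p>0$, and let $q>\nu$ be a power of
$p$. In the graded commutative Hopf algebra $H^\vee$, the $q$th powers of
homogeneous elements span a Hopf subalgebra. Its dual is a quotient algebra
of $H$ which vanishes in degrees $1,\dots,\nu$, and is therefore $k$. Thus
$f^q=0$ for every homogeneous $f\in H^\vee$ of nonzero degree. The space of
indecomposables of $H^\vee$ is dual to $P$. Counting monomials in a minimal
generating set gives
$$\dim H_{\le n}\le q^{\dim P_{\le n}} .$$
By Claim B the right side is polynomially bounded.
\end{proof}

We quote the following facts from F\'elix, Halperin and Thomas.

\begin{lemma}\cite{FHT2,FHT3}
\label{lem2.2}
A Hopf algebra of finite type is elliptic if and only if it has finite
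depth and polynomial growth. If $A$ is elliptic, then
$\bigoplus_r\Ext^r_A(k,A)$ is one-dimensional.
\end{lemma}

Recall that a Hopf algebra is a free module over each of its Hopf
subalgebras \cite[Theorem 4.4]{MM}. For $A$ of finite type put
$T_m(A)=\Tor^A_m(A^\vee,k)$. Its graded dual is $\Ext^m_A(k,A)$. If $A$ is
elliptic of depth $m$, then $T_m(A)$ is one-dimensional by Lemma
\ref{lem2.2}, and we denote its internal degree by $t(A)$. Here the dual of
$A_i$ is placed in degree $-i$.

\begin{lemma}
\label{lem2.3}
Let $A$ be a Hopf algebra of finite type.
\begin{enumerate}
\item[(a)] If $F=A\otimes B$ is a free module with $B=B_{\ge0}$, then
$\Tor^A_m(F^\vee,k)\cong T_m(A)\otimes B^\vee$.
\item[(b)] Let $A\subsetneq A'$ be elliptic Hopf algebras of depth $m$.
Suppose that the natural map
$\Tor^A_m(F^\vee,k)\to\Tor^{A'}_m(F^\vee,k)$ is nonzero for some free
$A'$-module $F=F_{\ge0}$. Then $t(A')<t(A)$.
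\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each degree of $F$ is a finite sum of spaces $A_i\otimes B_j$ with
$A_i$ finite dimensional. So $F^\vee\cong A^\vee\otimes B^\vee$, and $\Tor$
commutes with direct sums.

(b) As in (a), $F^\vee$ is a direct sum of shifted copies of $A'^\vee$. So
the natural map is nonzero for $F=A'$. In this case it commutes with the
action of $A'$ that comes from right multiplication on $F$.

Write $A'=A\otimes B$ as a left $A$-module, so that $B\cong k\otimes_AA'$.
Right multiplication by an element of $A'$ is given by a matrix over $A$.
The entries of positive degree act as zero on $T_m(A)$, because $T_m(A)$
lies in a single degree. So the isomorphism
$$\Tor^A_m(A'^\vee,k)\cong T_m(A)\otimes(k\otimes_AA')^\vee$$
of (a) is $A'$-linear. We have a nonzero $A'$-linear map from this module
to the trivial module $T_m(A')$. Dualizing gives a nonzero element of
$k\otimes_AA'$, of degree $t(A)-t(A')$, which is killed by $A'^+$. The
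right module $k\otimes_AA'$ is generated by its one-dimensional degree zero
part. It is not one-dimensional, since $A\neq A'$. So the element just
found has positive degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
The two cases exclude each other by Lemma \ref{lem2.2}. Assume that (b)
fails. Let $m=\depth H$, and choose $F$ as in \eqref{I0.1.1}. Choose a
homogeneous bar cycle $z\in F^\vee\otimes H^{\otimes m}$ which is not a
boundary.

Every finite subset of $H$ lies in a finite dimensional graded
subcoalgebra, and hence in a finitely generated Hopf subalgebra. So the
family $\mathcal A$ of finitely generated Hopf subalgebras $A$ with
$z\in F^\vee\otimes A^{\otimes m}$ is nonempty and directed, and its union
is $H$.

Let $A\in\mathcal A$. Then $F$ is free over $A$, and $z$ defines a nonzero
class in $\Tor^A_m(F^\vee,k)$. By Lemma \ref{lem2.3}(a), $T_m(A)\neq0$.
Since (b) fails, Proposition \ref{prop2.1} and Lemma \ref{lem2.2} show that
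$A$ is elliptic of depth $m$. The space $B^\vee$ in Lemma \ref{lem2.3}(a)
lies in degrees $\le0$, so $t(A)\ge\deg z$.

We may therefore choose $A\in\mathcal A$ with $t(A)$ minimal. If $A\neq H$,
there is $A'\in\mathcal A$ with $A\subsetneq A'$. The class of $z$ shows
that Lemma \ref{lem2.3}(b) applies, so $t(A')<t(A)$. This contradicts
minimality. Hence $H=A$ is elliptic.
\end{proof}

\section{Loop Space and Entropy Theorems}
\label{sec3}

For spaces of finite type, the next lemma is the depth theorem of F\'elix,
Halperin, Lemaire and Thomas \cite{FHLT}, see also
\cite[Section 35]{FHT5}. We adapt the argument to definition
\eqref{I0.1.1}, since we need it without the finite type hypothesis.

\begin{lemma}
\label{lem3.1}
Let $X$ be a simply connected CW complex with $\cat X\le n$. Then
$\depth H_*(\Omega X;k)\le n$.
\end{lemma}

\begin{proof}
Choose a topological group $G$ with $BG$ weakly equivalent to $X$. Let
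$R=C_*(G;k)$ and $H=H_*(R)=H_*(\Omega X;k)$. We work in the derived
category of differential graded left $R$-modules.

Let $E_sG\to B_sG$ be the $s$th stage of Milnor's construction. Since
$\cat X\le n$, the map $X\to BG$ factors up to homotopy through $B_nG$.
This gives a $G$-map from a weakly contractible $G$-space to $E_nG$. Hence
there is a morphism $k\to C_*(E_nG;k)$ which is nonzero on $H_0$. The space
$B_sG$ is obtained from $B_{s-1}G$ by attaching a cone, over which the
bundle is trivial. So $F_s=H_*(E_sG,E_{s-1}G;k)$ is a free $H$-module.

Put $Q_s=C_*(E_sG;k)^{\vee\vee}$ and $Q_{-1}=0$. The composite morphism
$k\to Q_n$ is still nonzero on $H_0$, and
$H_*(Q_s/Q_{s-1})=F_s^{\vee\vee}$. Suppose that $\depth H>n$. Then
\begin{equation}
\label{I3.1.1}\tag{I3.1.1}
\Ext^r_H(k,H_*(Q_s/Q_{s-1}))=\Tor_r^H(F_s^\vee,k)^\vee=0
\qquad(r,s\le n).
\end{equation}

Take an Eilenberg--Moore resolution of $k$ over $R$, see
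\cite[Section 20]{FHT5}. It has a filtration
$0=L_{-1}\subset L_0=R\subset L_1\subset\cdots$ whose quotients are sums of
shifts of $R$. The homologies of these quotients, with the connecting maps,
form a free resolution of $k$ over $H$.

Let $s\le n$ and $N=Q_s/Q_{s-1}$. We claim that every morphism
$f:L_{s+1}\to N$ vanishes on $L_s$. Suppose that $f$ vanishes on $L_{r-1}$,
where $0\le r\le s$. Then $f$ factors through $L_{s+1}/L_{r-1}$. The
restriction of this factorization to $L_r/L_{r-1}$ extends over
$L_{r+1}/L_{r-1}$. So it is an $r$-cocycle of the free resolution, with
values in $H_*(N)$. By \eqref{I3.1.1} it is a coboundary, and so it factors
through the connecting morphism $L_r/L_{r-1}\to\Sigma L_{r-1}$. Hence $f$
vanishes on $L_r$. The claim follows by induction on $r$.

By the claim, the restriction to $L_s$ of any morphism $L_{s+1}\to Q_s$
lifts to $Q_{s-1}$. Start with $L_{n+1}\to k\to Q_n$ and apply this for
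$s=n,\dots,0$. We find that $L_0\to Q_n$ factors through $Q_{-1}=0$. But
this morphism is nonzero on $H_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.3}]
The Pontryagin algebra $H_*(\Omega X;k)$ is a connected cocommutative Hopf
algebra. It has finite depth by Lemma \ref{lem3.1}, so Theorem \ref{thm0.2}
applies.
\end{proof}

Let $M$ be a closed connected Riemannian manifold. We now take $\Omega M$
to be the space of based loops $[0,1]\to M$ of Sobolev class $W^{1,2}$,
which is homotopy equivalent to the space of continuous based loops. Let
$\Omega^TM$ consist of the loops with $\int_0^1|\dot\gamma|^2\le T^2$, and
put
$$r_k(T)=\rank\big(H_*(\Omega^TM;k)\to H_*(\Omega M;k)\big).$$
The next result is due to Macarini and Schlenk. For geodesic flows it goes
back to Gromov, Yomdin and Paternain, see \cite{Pa}.

\begin{lemma}\cite{MS}
\label{lem3.2}
Suppose that $\liminf_{T\to\infty}T^{-1}\log r_k(T)>0$ for some prime field
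$k$. Then every $C^\infty$ Reeb flow on $S^*M$ has positive topological
entropy.
\end{lemma}

Estimating the length of a Pontryagin product by the lengths of its factors
is a standard device, used for example in \cite{FS}.

\begin{proof}[Proof of Theorem \ref{thm0.4}]
Betti numbers depend only on the characteristic, so we may assume that $k$
is a prime field. The space $\Omega\widetilde M$ is the component of
contractible loops in $\Omega M$. So $H=H_*(\Omega\widetilde M;k)$ is a
subalgebra of $H_*(\Omega M;k)$.

Suppose that $H$ is not elliptic. Since $\widetilde M$ is a finite
dimensional complex, Theorem \ref{thm0.3} gives homogeneous classes
$x_1,\dots,x_b\in H^+$ that generate a subalgebra $A$ of exponential
growth. Cycles have compact support, so there is $L$ such that every $x_i$
is represented in $\Omega^LM$. Concatenating $j$ loops from $\Omega^LM$,
each traversed in time $1/j$, gives a loop in $\Omega^{jL}M$. The space
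$A_{\le n}$ is spanned by products of at most $n$ of the $x_i$. Therefore
\begin{equation}
\label{I3.2.1}\tag{I3.2.1}
r_k(nL)\ge\dim A_{\le n}\ge K^n
\end{equation}
for some $K>1$ and all large $n$. By Lemma \ref{lem3.2} this contradicts
the hypothesis. So $H$ is elliptic, and (b) follows.

Since $H$ is connected and of finite type, $\Tor^H(k,k)$ is finite
dimensional in each total degree. It is the second page of the bar spectral
sequence converging to $H_*(\widetilde M;k)$. So each
$H_i(\widetilde M;k)$ is finite dimensional. These groups vanish for
$i>\dim M$, which proves (a).

Finally let $k=\mathbb Q$. By \cite{MM}, $H$ is the enveloping algebra of
$\pi_*(\Omega\widetilde M)\otimes\mathbb Q$. This Lie algebra is finite
dimensional, by the proof of Proposition \ref{prop2.1}. Together with (a),
this says that $\widetilde M$ has the rational homotopy type of a finite
elliptic complex.
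\end{proof}

If (a) or (b) of Theorem \ref{thm0.4} fails, then $H$ is not elliptic and
\eqref{I3.2.1} holds. Append a fixed path to all loops and apply the Morse
inequalities for the energy functional. This shows that, for any metric,
two non-conjugate points are joined by at least $e^{cT}$ geodesics of
length at most $T$, for some $c>0$ and all large $T$. This is the bound
announced in the introduction.

We close with an example showing that the depth hypothesis in Theorem
\ref{thm0.2} cannot be replaced by finite generation.

\begin{example}
\label{ex3.3}
Let $k$ have characteristic zero. Let $\mathfrak l$ be the Lie algebra with
basis $e_1,e_2,\dots$, where $\deg e_i=2i$ and $[e_i,e_j]=(j-i)e_{i+j}$.
Put $H=U(\mathfrak l)$. Then:
\begin{enumerate}
\item[(a)] $H$ is generated by $e_1$ and $e_2$;
\item[(b)] $\dim H_{2n}$ is the number of partitions of $n$, so the growth
of $H$ is neither polynomial nor exponential;
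\item[(c)] consequently $\Ext^m_H(k,H)=0$ for all $m$, by Theorem
\ref{thm0.2}.
\end{enumerate}
\end{example}

\end{document}
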